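\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\MC}{\mathcal{MC}}
\newcommand{\Proj}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Se}{\mathbf{S}}
\newcommand{\Ke}{\mathbf{K}}
\newcommand{\Cd}{\mathcal{C}^{\dagger}}
\newcommand{\dg}{d^{\dagger}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Approximate realizations]{Approximate realizations of groups of mapping classes collapse to exact ones}
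\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented surface of genus at least two, and let $G$ be a group of homeomorphisms of $M$ whose image $H$ in the mapping class group is non-elementary. We prove that either $G$ contains a map that is isotopic to the identity and pseudo-Anosov relative to a finite set, or $G$ is semi-conjugate to a realization of $H$. We also find the exact growth rate below which the errors in a set theoretic section over $H$ can be removed. It follows that Thurston's conjecture on the non-realizability of the mapping class group holds in a stable form. The relations of this group cannot be satisfied by homeomorphisms up to bounded error, up to a normal subgroup of maps of zero entropy, or up to a central or amenable extension.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $M$ is a closed oriented surface of genus at least two. We write $\Homeo(M)$ for its group of orientation preserving homeomorphisms, $\MC(M)$ for its mapping class group, and $\Proj:\Homeo(M)\to\MC(M)$ for the quotient map, whose kernel is $\Homeo_0(M)$. A subgroup $H<\MC(M)$ is \emph{realizable} if $\Proj$ has a homomorphic section over $H$. The sections problem \cite[Problem 6.5]{farb} asks which subgroups are realizable. One can always lift the generators of $H$, and each relation of $H$ then gives an element of $\Homeo_0(M)$. When $H$ is not realizable, how far from the identity must these elements be?

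Morita \cite{mor} proved that in large genus $\MC(M)$ does not lift to the diffeomorphism group. Thurston's conjecture that $\MC(M)$ is not realizable was proved by Markovic \cite{ma} in genus greater than five, and by Markovic and \v Sari\'c \cite{m-s} in every genus at least two. Other proofs were found by Le Calvez \cite{lc}, Chen \cite{ch}, and Chen and Salter \cite{c-s}, and Chen and Markovic \cite{c-m} treated area preserving realizations of the Torelli group. These theorems say that some relation must fail. They leave open the possibility that the failure is slight, for example that a central extension of $\MC(M)$ lifts. We show that the failure is always severe.

Call a homeomorphism \emph{relatively pseudo-Anosov} if it is isotopic to a pseudo-Anosov map relative to some finite invariant set. Such a map has positive topological entropy \cite{flp}.

\begin{theorem}\label{main}
Let $G<\Homeo(M)$ be any group with $\Proj(G)=\MC(M)$. Then $G\cap\Homeo_0(M)$ contains a free group of rank two in which every nontrivial element is relatively pseudo-Anosov.
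\end{theorem}

This follows from \cite{m-s} and a general dichotomy. A subgroup of $\MC(M)$ is \emph{non-elementary} if it contains two pseudo-Anosov classes with no common invariant foliation. A subset of a surface is \emph{cellular} if it is the intersection of a sequence of closed discs, each lying in the interior of the previous one.

\begin{definition}
Let $G<\Homeo(M)$, and let $N<\Homeo_0(M)$ be a normal subgroup of $G$. We say that $N$ is collapsible if there are a homomorphism $\rho:G\to\Homeo(M)$ that is trivial on $N$, and a continuous map $q:M\to M$ that is homotopic to the identity and has cellular fibres, such that
$$
q\circ g=\rho(g)\circ q \quad\text{for every } g\in G.
$$
\end{definition}

In this situation $\rho(g)$ is homotopic, and therefore isotopic, to $g$. So if $G\cap\Homeo_0(M)$ is collapsible then $\rho$ induces a homomorphic section over $\Proj(G)$.

\begin{theorem}\label{dichotomy}
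Let $G<\Homeo(M)$ be a group such that $\Proj(G)$ is non-elementary, and let $N<\Homeo_0(M)$ be a normal subgroup of $G$. Then exactly one of the following holds.
\begin{enumerate}
\item $N$ is collapsible.
\item $N$ contains a free group of rank two in which every nontrivial element is relatively pseudo-Anosov.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{criterion}
For a non-elementary group $H<\MC(M)$ the following are equivalent.
\begin{enumerate}
\item $H$ is realizable.
\item $H=\Proj(G)$ for some group $G<\Homeo(M)$ such that every element of $G\cap\Homeo_0(M)$ has zero topological entropy.
\item Some surjective homomorphism $H'\to H$, whose kernel contains no free group of rank two, lifts to a homomorphism $H'\to\Homeo(M)$.
\end{enumerate}
In particular, no extension of $\MC(M)$ with amenable kernel lifts to $\Homeo(M)$.
\end{corollary}

An oriented $M$-bundle over a connected manifold $B$ is \emph{topologically flat} if its monodromy $\pi_1(B)\to\MC(M)$ lifts to $\Homeo(M)$.

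\begin{corollary}\label{connection}
Suppose that a smooth oriented $M$-bundle with non-elementary monodromy has a connection whose holonomy around every contractible loop has zero topological entropy. Then the bundle is topologically flat.
\end{corollary}

The failure of a relation can also be measured by distance. Fix a hyperbolic metric on $M$, with universal cover $(\Hy,d)$ and deck group $\Gamma$. Every $h\in\Homeo_0(M)$ has a unique lift $\wh h$ that commutes with $\Gamma$, and we set $\|h\|=\max_x d(x,\wh h(x))$. A \emph{set theoretic section} over $H$ is any map $\E:H\to\Homeo(M)$ with $\Proj(\E(a))=a$ for all $a\in H$. Its \emph{defect} is the function
$$
\Delta(a,b)=\|\E(a)\E(b)\E(ab)^{-1}\|.
$$

\begin{theorem}\label{defect}
Let $H<\MC(M)$ contain a pseudo-Anosov class $\varphi$ with dilatation $\lambda$. Suppose that a set theoretic section $\E$ over $H$ satisfies
\begin{equation}\label{small}
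\Delta(\varphi^k a,b)=o(\lambda^{|k|})\quad\text{as } k\to\pm\infty,
\end{equation}
for all fixed $a,b\in H$. Then there are a homomorphic section $\E'$ over $H$, and a continuous map $q:M\to M$ homotopic to the identity and with cellular fibres, such that $q\circ\E(a)=\E'(a)\circ q$ for every $a\in H$.

The rate is sharp: every such $H$ has a set theoretic section that satisfies \eqref{small} with $O$ in place of $o$.
\end{theorem}

So no set theoretic section over $\MC(M)$ has bounded defect, or defect that is subexponential in the word length. These results use the theorem of \cite{m-s} and do not reprove it. They also do not decide whether subgroups of finite index, or surface subgroups, are realizable. They show that for non-elementary groups such questions are equivalent to their approximate versions.

The closest earlier results concern a single map. Markovic \cite{ma} used upper semi-continuous decompositions to collapse homeomorphisms that commute with a map in an Anosov class. For $f$ in a pseudo-Anosov class, Franks and Handel \cite{f-h} showed that an element of $\Homeo_0(M)$ commuting with $f$ preserves each component of each fibre of Fathi's semi-conjugacy \cite{fa}. Garc\'{\i}a-Sassi and Tal \cite{g-t} construct a canonical cellular quotient of such an $f$. On the torus, Hensel and Le Roux \cite{h-l} relate stabilizers of boundary points of the fine curve graph to shadowing. In our setting nothing is assumed to commute, and the quotient has to carry an action of the whole group.

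Section 2 recalls Fathi's map $\Theta$. In Section 3 we show that a normal subgroup which preserves $\Theta$ is collapsible. The main point is that it acts equicontinuously on a suitable quotient surface. In Section 4 we show that a homeomorphism which moves an $f$-orbit in the fine curve graph by a bounded amount preserves $\Theta$. The theorems are deduced in Section 5, with the help of a theorem of Guih\'eneuf and Militon \cite{g-m}.

\section{Lifts and the semi-conjugacy to trees}

\subsection{Lifts}
A lift to $\Hy$ of a homeomorphism of $M$ induces an automorphism of $\Gamma$ by conjugation. It extends to a homeomorphism of the closed disc $\Hy\cup S^1$, and its action on $S^1$ depends only on this automorphism. The centre of $\Gamma$ is trivial, so different lifts of the same homeomorphism induce different automorphisms. If $h\in\Homeo_0(M)$ then $\wh h$ is the identity on $S^1$, and for every lift $\wt g$ of a homeomorphism $g$ we have
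\begin{equation}\label{conj}
\wt g\,\wh h\,\wt g^{-1}=\wh{ghg^{-1}}.
\end{equation}

\subsection{Fathi's map}\label{fathi}
We use \cite{flp} and \cite{c-b} for standard facts about foliations and laminations. Let $f\in\Homeo(M)$ be isotopic to a pseudo-Anosov homeomorphism $\Phi$ with dilatation $\lambda$. Let $F$ and $A$ be lifts of $f$ and $\Phi$ that induce the same automorphism of $\Gamma$. The singular flat metric of $\Phi$ lifts to a CAT(0) metric $d_0$ on $\Hy$, which is quasi-isometric to $d$.

The leaf spaces $T^s$ and $T^u$ of the lifted stable and unstable foliations are $\R$-trees, on which $\Gamma$ acts by isometries. We write $d_T$ for the distance in either tree or its completion. The projections $Q^s:\Hy\to T^s$ and $Q^u:\Hy\to T^u$ are $1$-Lipschitz for $d_0$, and
\begin{equation}\label{proper}
d_0(x,y)\le d_T(Q^sx,Q^sy)+d_T(Q^ux,Q^uy).
\end{equation}
The map $A$ acts on $T^s$ multiplying distances by $\lambda$, and on $T^u$ multiplying them by $\lambda^{-1}$. Since $F$ and $A$ are a bounded distance apart, the limits
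$$
\theta^s=\lim_{k\to+\infty}A^{-k}Q^sF^k,\qquad
\theta^u=\lim_{k\to-\infty}A^{-k}Q^uF^k
$$
exist uniformly, with values in the completions $\overline{T^s}$ and $\overline{T^u}$ (see \cite{fa} and \cite[Section 2]{f-h}). Each of the maps $\theta=\theta^s,\theta^u$ is continuous and $\Gamma$-equivariant, is a bounded distance from the corresponding $Q$, and satisfies $\theta F=A\theta$. We set
$$
\Theta=(\theta^s,\theta^u):\Hy\to\overline{T^s}\times\overline{T^u}.
$$
By \eqref{proper} there is $R>0$ such that every fibre of $\Theta$ has hyperbolic diameter at most $R$.

\section{The invariant decomposition}

The aim of this section is the following statement.

\begin{proposition}\label{collapse}
Let $G<\Homeo(M)$, and let $N<\Homeo_0(M)$ be a normal subgroup of $G$. Let $\Theta$ be as in Section \ref{fathi}. If $\Theta\circ\wh h=\Theta$ for every $h\in N$, then $N$ is collapsible.
\end{proposition}

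\subsection{The construction}
Let $\wt G$ be the group of all lifts of elements of $G$. It contains $\Gamma$. For $x,y\in\Hy$ write $x\approx y$ if $\Theta(gx)=\Theta(gy)$ for every $g\in\wt G$. This is a closed, $\wt G$-invariant equivalence relation, and its classes are compact sets of diameter at most $R$. By \eqref{conj} and the normality of $N$,
\begin{equation}\label{classes}
\wh h(x)\approx x\quad\text{for all } h\in N,\ x\in\Hy.
\end{equation}

Let $\Ke$ be the collection of connected components of the classes. If members of $\Ke$ converge in the Hausdorff metric, then the limit is connected and lies in one class, so it lies in one member of $\Ke$.

For $K\in\Ke$ let $K^*$ be the union of $K$ and the bounded components of $\Hy\setminus K$. This is a continuum with connected complement. Its frontier is contained in $K$, and its diameter is at most $2R$.

For distinct $K_1,K_2\in\Ke$ the sets $K_1^*$ and $K_2^*$ are nested or disjoint. Indeed, suppose that $K_2$ lies in a bounded component $U$ of $\Hy\setminus K_1$. The set $\Hy\setminus U$ is connected, unbounded and disjoint from $K_2$, so $K_2^*\subset U\subset K_1^*$. The same holds with the indices exchanged. In the remaining case each $K_i$ lies in the unbounded complementary component of the other. Then the connected set $K_1^*$ misses $K_2$, so it lies in the unbounded component of $\Hy\setminus K_2$.

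\begin{lemma}\label{limit}
Suppose that the sets $K_i\in\Ke$ converge to a subset of $K\in\Ke$, and that points $x_i\in K_i^*$ converge to $x$. Then $x\in K^*$.
\end{lemma}

\begin{proof}
Otherwise $x$ lies in the unbounded component of $\Hy\setminus K$. Choose a small closed disc about $x$ and a proper ray starting at $x$, both disjoint from $K$. Their union is closed, connected and unbounded. For large $i$ it contains $x_i$ and misses $K_i$. This contradicts $x_i\in K_i^*$.
\end{proof}

Let $\Se$ be the collection of those sets $K^*$, $K\in\Ke$, that are maximal under inclusion.

\begin{lemma}\label{partition}
The collection $\Se$ is a $\wt G$-invariant partition of $\Hy$, and the associated equivalence relation is closed.
\end{lemma}

\begin{proof}
Fix $x\in\Hy$. The sets $K^*$ that contain $x$ are totally ordered by inclusion. Choose a dense sequence $y_1=x,y_2,y_3,\dots$ in their union, and choose $K_i\in\Ke$ with $y_1,\dots,y_i\in K_i^*$. A subsequence of the $K_i$ converges to a subset of some $K\in\Ke$. By Lemma \ref{limit} the set $K^*$ contains every $y_j$, so it is the largest of the sets in question. Hence $\Se$ covers $\Hy$. Distinct maximal sets are disjoint, and the invariance is clear.

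Let $x_i,y_i\in K_i^*$, with $x_i\to x$ and $y_i\to y$. After passing to a subsequence, Lemma \ref{limit} puts $x$ and $y$ in a common set $K^*$, and hence in a common member of $\Se$.
\end{proof}

Every $S\in\Se$ is a non-separating plane continuum, so it is cellular. A nontrivial element of $\Gamma$ preserves no nonempty bounded set, so it moves $S$ off itself. Therefore a small disc neighbourhood of $S$ embeds in $M$. Since the members of $\Se$ have bounded diameters, Lemma \ref{partition} shows that $\Se$ projects to an upper semi-continuous decomposition of $M$ into cellular sets.

By Moore's theorem (see \cite[Theorem 2.1]{ma}), the members of such a decomposition are the fibres of a continuous surjection $q:M\to M$ homotopic to the identity. The decomposition is $G$-invariant and $q$ is a quotient map. Thus the formula $\rho(g)\circ q=q\circ g$ defines a homomorphism $\rho:G\to\Homeo(M)$, and $\rho(g)$ is isotopic to $g$.

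Let $\wt q:\Hy\to\Hy$ be the lift of $q$ that commutes with $\Gamma$. It is a bounded distance from the identity, hence proper, and its fibres are the members of $\Se$. For $h\in N$ we have
\begin{equation}\label{semi}
\wt q\circ\wh h=\wh{\rho(h)}\circ\wt q,
\end{equation}
since both sides commute with $\Gamma$ and cover the same map.

\subsection{The action of $N$ on the quotient}
By \eqref{classes} the group $N$ preserves each class, but it could permute the components of a class. We now rule out that this produces a nontrivial action on the quotient.

\begin{lemma}\label{equi}
The family $\rho(N)$ is uniformly equicontinuous.
\end{lemma}

\begin{proof}
For $S\in\Se$ let $K(S)$ be the member of $\Ke$ with $K(S)^*=S$. It is unique because it contains the frontier of $S$. Set
$$
Y=\bigcup_{S\in\Se}K(S).
$$
The set $Y$ is closed. To see this, let $x_i\in K(S_i)$ converge to $x\in S$. If $S_i=S$ for infinitely many $i$, then $x\in K(S)$. If not, then $x$ is a frontier point of $S$, and again $x\in K(S)$. So the restriction of $\wt q$ to $Y$ is a proper surjection onto $\Hy$, whose fibres $K(S)$ are connected. It follows that $Y\cap\wt q^{-1}(B)$ is a continuum whenever $B$ is one.

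Suppose that the lemma is false. Then there are $\epsilon>0$, elements $h_i\in N$, and geodesic segments $B_i\subset\Hy$ that converge to a single point $y$, such that
\begin{equation}\label{big}
\diam \wh{\rho(h_i)}(B_i)\ge\epsilon.
\end{equation}
Put $C_i=Y\cap\wt q^{-1}(B_i)$. These continua stay in a compact set, and they accumulate only on $K=Y\cap\wt q^{-1}(y)$, which is a member of $\Ke$. By \eqref{classes} the continua $\wh h_i(C_i)$ also stay in a compact set. We may assume that they converge to a continuum $C$.

Every point of $C$ is a limit of points $\wh h_i(x_i)$ with $x_i\in C_i$. Since $\wh h_i(x_i)\approx x_i$ and the relation is closed, this point is equivalent to the points of $K$. So $C$ is a connected subset of one class. Hence it lies in one member of $\Ke$, and $\wt q(C)$ is a point. By \eqref{semi} the sets $\wh{\rho(h_i)}(B_i)=\wt q(\wh h_i(C_i))$ converge to this point, which contradicts \eqref{big}.
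\end{proof}

\begin{proof}[Proof of Proposition \ref{collapse}]
Let $h\in N$ and $g=\rho(h)$. By Lemma \ref{equi} and the Arzel\`a--Ascoli theorem, some sequence $g^{n_i}$ with $n_{i+1}-n_i\to\infty$ converges uniformly. Then $g^{n_{i+1}-n_i}$ converges uniformly to the identity, that is, $g$ is recurrent. Kolev and P\'erou\`eme \cite{k-p} proved that a recurrent homeomorphism of a compact surface of negative Euler characteristic is periodic. A periodic element of $\Homeo_0(M)$ is the identity, because it is conjugate to an isometry of a hyperbolic metric. Thus $\rho$ is trivial on $N$.
\end{proof}

\section{The fine curve graph and the circle at infinity}

\subsection{Normal subgroups}
By a \emph{curve} we mean a non-contractible simple closed curve in $M$, and not its isotopy class. The \emph{fine curve graph} $\Cd$ has the curves as vertices, and its edges join disjoint curves. It is connected and Gromov hyperbolic \cite{bhw}, \cite{bhmmw}. We denote its metric by $\dg$. The next result is part of the main theorem of \cite{g-m}.

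\begin{theorem}[Guih\'eneuf--Militon]\label{gm}
For $h\in\Homeo_0(M)$ the following are equivalent: $h$ is a hyperbolic isometry of $\Cd$; $h$ is relatively pseudo-Anosov; the set of homological rotation vectors of the ergodic measures of $h$ has nonempty interior.
\end{theorem}

\begin{lemma}\label{normal}
Let $G$ and $N$ be as in Theorem \ref{dichotomy}. Then either $N$ has bounded orbits in $\Cd$, or $N$ contains a free group of rank two in which every nontrivial element is relatively pseudo-Anosov.
\end{lemma}

\begin{proof}
Choose $f,g\in G$ whose classes are pseudo-Anosov with no common invariant foliation. These classes are hyperbolic isometries of the usual curve graph \cite{m-m}, with disjoint pairs of fixed points in its boundary \cite{kl}. The natural map from $\Cd$ to the curve graph is equivariant and $1$-Lipschitz. So $f$ and $g$ are hyperbolic isometries of $\Cd$, and for any curve $c$ we have $\dg(f^ic,g^jc)\to\infty$ as $|i|+|j|\to\infty$. Hence their pairs of fixed points in $\partial\Cd$ are disjoint. In particular, $G$ preserves no subset of $\partial\Cd$ with one or two elements.

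We apply Gromov's classification of isometric actions on hyperbolic spaces (see \cite[Section 3]{ccmt}). If the orbits of $N$ are unbounded, then its action is horocyclic, lineal, focal, or of general type. In the first three cases $N$ determines a canonical point or pair of points in $\partial\Cd$. This set would be invariant under $G$, since $G$ normalizes $N$. So the action is of general type. By ping-pong $N$ then contains a free group of rank two whose nontrivial elements are hyperbolic, and Theorem \ref{gm} applies to each of them.
\end{proof}

\subsection{The limit set of a point relative to a curve}
The lifts of a curve $c$ form a locally finite family of disjoint proper lines in $\Hy$, each with two endpoints on $S^1$. If $x\in\Hy$ is on none of them, we let $L(c,x)\subset S^1$ be the set of accumulation points of the complementary component that contains $x$. We record three properties.
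\begin{itemize}
\item[(L1)] The endpoints of a lift of $c$ that is nearest to $x$ belong to $L(c,x)$.
\item[(L2)] The endpoints of a lift of $c$ do not separate two points of $L(c,x)$.
\item[(L3)] If $c$ and $c'$ are disjoint, then $L(c,x)\cap L(c',x)\ne\emptyset$.
\end{itemize}
Property (L1) holds because a nearest lift is part of the frontier of the component, and (L2) holds because the component lies on one side of each lift. For (L3), remove the lifts of both curves. The component containing $x$ has a whole lift in its frontier, and the endpoints of that lift belong to both sets.

We return to the notation of Section \ref{fathi}. A non-singular leaf $\ell$ of the lifted stable foliation is a $d_0$-geodesic. It has two endpoints on $S^1$, and different non-singular leaves have no common endpoint. We regard $\ell$ also as a point of $T^s$. The next lemma shows that the sets $L$ detect the position of $\theta^s(x)$.

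\begin{lemma}\label{side}
Let $c$ be a curve, and let $x\in\Hy$. Let $\ell,\ell'$ be non-singular stable leaves such that $\ell$ is an interior point of the segment $[\theta^s(x),\ell']\subset\overline{T^s}$. Let $U$ be the component of $\Hy\setminus\ell$ that does not contain $\ell'$, and let $I\subset S^1$ be the closed arc on which $U$ accumulates. Then for all large $k$ for which $L(f^{-k}c,x)$ is defined, this set meets $I$.
\end{lemma}

\begin{proof}
Put $\epsilon=d_T(\theta^s(x),\ell)>0$. If $z\notin U$, then the segment from $\theta^s(x)$ to $Q^sz$ passes through $\ell$. So $U$ contains every $z$ with $d_T(Q^sz,\theta^s(x))<\epsilon$. Now apply $A^k$. The point $A^k\theta^s(x)=\theta^s(F^kx)$ is within a constant $C$ of $Q^sF^kx$. Therefore $A^kU$ contains the open $d_0$-ball of radius $\lambda^k\epsilon-C$ about $F^kx$.

A lift of $c$ nearest to $F^kx$ is within a bounded distance of this point. It is also within a bounded Hausdorff distance of a $d_0$-geodesic line $\sigma_k$ with the same endpoints. Neither bound depends on $k$. So $\sigma_k$ meets $A^kU$ when $k$ is large.

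The line $A^k\ell$ is a geodesic in a CAT(0) space, so its intersection with $\sigma_k$ is connected or empty. Hence a ray of $\sigma_k$ stays in $A^kU$, and an endpoint of $\sigma_k$ lies in $A^kI$. By (L1) this endpoint belongs to $L(c,F^kx)=F^kL(f^{-k}c,x)$. The lemma follows since $F=A$ on $S^1$.
\end{proof}

\subsection{Bounded displacement of curves}
The passage to limiting laminations in the next proof follows the argument of Kobayashi and Luo that is used in \cite{m-m} to show that the curve graph is unbounded.

\begin{proposition}\label{curves}
Let $f$ be as in Section \ref{fathi}, let $c$ be a curve, and let $h\in\Homeo_0(M)$. If the numbers $\dg(f^{-k}c,hf^{-k}c)$, $k\in\Z$, are bounded, then $\Theta\circ\wh h=\Theta$.
\end{proposition}

\begin{proof}
It is enough to prove that $\theta^s\circ\wh h=\theta^s$, since $\theta^u$ is the map $\theta^s$ associated to $f^{-1}$.

Let $\Lambda$ be the geodesic lamination corresponding to the stable foliation, and let $\wt\Lambda$ be its lift. It is minimal, it has no isolated leaves, and its complementary regions are ideal polygons. Only finitely many leaves of $\wt\Lambda$ end at a given point of $S^1$. Each non-singular stable leaf has the same endpoints as a leaf of $\wt\Lambda$.

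For $\xi,\eta\in S^1$ write $\xi\sim\eta$ if they are not separated by the endpoints of any leaf of $\wt\Lambda$. This is an equivalence relation. Indeed, if some leaf separates $\xi$ from $\zeta$, then so do infinitely many leaves. One of them does not end at $\eta$, and it separates $\eta$ from $\xi$ or from $\zeta$.

By assumption there are an integer $m\ge0$ and a sequence of values $k\to+\infty$ for which we have paths
$$
f^{-k}c=c_k^0,\ c_k^1,\ \dots,\ c_k^m=h^{-1}f^{-k}c
$$
in $\Cd$. After passing to a subsequence, the closed geodesics homotopic to $c_k^i$ converge in the Hausdorff metric to a geodesic lamination $\Lambda^i$, for each $i$.

We claim that $\Lambda\subset\Lambda^i$ for every $i$. This holds for $i=0$, because the classes of the curves $f^{-k}c$ converge projectively to the stable foliation. Suppose that it holds for some $i<m$. Since $c_k^i$ and $c_k^{i+1}$ are disjoint, $\Lambda^{i+1}$ does not cross $\Lambda^i$. So every leaf of $\Lambda^{i+1}$ is a leaf of $\Lambda$ or a diagonal of a complementary polygon. In both cases its closure contains $\Lambda$. This proves the claim.

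Let $x\in\Hy$ be a point that lies on no lift of any of the curves $c_k^i$. Such points are dense by Baire's theorem, so it is enough to show that $\theta^s(\wh hx)=\theta^s(x)$. Pass to a further subsequence, so that for each $i$ the sets $L(c_k^i,x)$ converge to a nonempty compact set $L^i\subset S^1$.

Every leaf of $\wt\Lambda$ is a limit of lifts of the geodesics homotopic to $c_k^i$. By (L2) it cannot separate two points of $L^i$. So each $L^i$ lies in a single class of $\sim$. By (L3) and compactness, $L^i$ meets $L^{i+1}$. We conclude that
\begin{equation}\label{oneclass}
L^0\cup L^m\ \text{ lies in a single class of }\sim.
\end{equation}

Assume that $\theta^s(x)\ne\theta^s(\wh hx)$. The interior of the segment joining these two points lies in $T^s$, and only countably many leaves are singular. So this interior contains three non-singular leaves $\ell_1,\ell_2,\ell_3$, listed in order starting from $\theta^s(x)$. For $j=1,3$ let $I_j\subset S^1$ be the closed arc cut off by $\ell_j$ on the side away from $\ell_2$. The endpoints of $\ell_2$ separate $I_1$ from $I_3$.

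By Lemma \ref{side} the set $L^0$ meets $I_1$. Since $\wh h$ is the identity on $S^1$, we have $L(c_k^m,x)=L(f^{-k}c,\wh hx)$. Lemma \ref{side}, applied to the point $\wh hx$, now shows that $L^m$ meets $I_3$. This contradicts \eqref{oneclass}.
\end{proof}

\section{The proofs of the theorems}

\subsection{The proof of Theorem \ref{dichotomy}}
Suppose that (2) fails, and fix a curve $c$. By Lemma \ref{normal} there is $D$ such that $\dg(c,hc)\le D$ for all $h\in N$. Choose $f\in G$ whose class is pseudo-Anosov, and let $\Theta$ be the associated map. Since $N$ is normal, for all $h\in N$ and $k\in\Z$ we have
$$
\dg(f^{-k}c,hf^{-k}c)=\dg(c,f^khf^{-k}c)\le D.
$$
Proposition \ref{curves} gives $\Theta\circ\wh h=\Theta$ for all $h\in N$, and Proposition \ref{collapse} shows that $N$ is collapsible.

It remains to see that (1) excludes (2). Suppose that $N$ is collapsible, and let $\wt q$ be the lift of $q$ that commutes with $\Gamma$. It is within some distance $C$ of the identity. For $h\in N$ we have $\wt q\circ\wh h=\wt q$, as in \eqref{semi}. Thus $\|h^n\|\le 2C$ for all $n$, and every rotation vector of $h$ is zero. By Theorem \ref{gm} the map $h$ is not relatively pseudo-Anosov. \qed

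\subsection{The proofs of Theorem \ref{main} and the corollaries}
Let $\Proj(G)=\MC(M)$. If $G\cap\Homeo_0(M)$ were collapsible, then $\MC(M)$ would be realizable, and this is false by \cite[Theorem 1.1]{m-s}. So Theorem \ref{main} follows from Theorem \ref{dichotomy}.

In Corollary \ref{criterion} it is clear that (1) implies (2) and (3). If (3) holds, let $G$ be the image of $H'$ in $\Homeo(M)$. Then $G\cap\Homeo_0(M)$ is a quotient of the kernel of $H'\to H$, so it contains no free group of rank two. If (2) holds, then $G\cap\Homeo_0(M)$ contains no relatively pseudo-Anosov map. In both cases this subgroup is collapsible by Theorem \ref{dichotomy}, and $H$ is realizable.

For Corollary \ref{connection}, let $G$ be the group of holonomies of piecewise smooth loops at a base point of $B$. The holonomies of contractible loops form a normal subgroup $N<\Homeo_0(M)$. The monodromy factors as $\pi_1(B)\to G/N\to\MC(M)$. By Theorem \ref{dichotomy} the group $N$ is collapsible. The composition of $\pi_1(B)\to G/N$ with the homomorphism induced by $\rho$ is the required lift. \qed

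\subsection{The proof of Theorem \ref{defect}}
Regard $H$ as a subgroup of $\Out(\Gamma)$, and let $\wt H$ be its preimage in $\Aut(\Gamma)$. If $\alpha\in\wt H$ projects to $a\in H$, let $E(\alpha)$ be the lift of $\E(a)$ that induces $\alpha$. If $\beta\in\wt H$ projects to $b$, then $E(\alpha)E(\beta)E(\alpha\beta)^{-1}$ commutes with $\Gamma$. So there is a constant $C$ such that
\begin{equation}\label{error}
d_T\big(QE(\alpha)E(\beta)x,\ QE(\alpha\beta)x\big)\le C\big(\Delta(a,b)+1\big)
\end{equation}
for all $\alpha,\beta,x$, where $Q$ is either of the projections $Q^s,Q^u$ associated to $\varphi$.

Choose $\psi\in\wt H$ that projects to $\varphi$, and apply Section \ref{fathi} to $f=\E(\varphi)$ and $F=E(\psi)$. We first show that
\begin{equation}\label{formula}
\theta^s=\lim_{k\to+\infty}A^{-k}Q^sE(\psi^k),\qquad
\theta^u=\lim_{k\to-\infty}A^{-k}Q^uE(\psi^k).
\end{equation}
Write $|u,v|$ for the supremum distance between two maps to a tree. It is finite when both maps are continuous and $\Gamma$-equivariant. This is the case for $\theta^s$ and $u_k=A^{-k}Q^sE(\psi^k)$. Since $A^{-1}\theta^sF=\theta^s$, the inequality \eqref{error} gives
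\begin{align*}
|u_{k+1},\theta^s|&\le|u_{k+1},A^{-1}u_kF|+|A^{-1}u_kF,\theta^s|\\
&\le C\lambda^{-k-1}\big(\Delta(\varphi^k,\varphi)+1\big)+\lambda^{-1}|u_k,\theta^s|.
\end{align*}
By \eqref{small} the first term tends to zero as $k\to+\infty$, and therefore so does $|u_k,\theta^s|$. In the same way the maps $v_k=A^{-k}Q^uE(\psi^k)$ satisfy
$$
|v_{k-1},\theta^u|\le C\lambda^{k-1}\big(\Delta(\varphi^{k-1},\varphi)+1\big)+\lambda^{-1}|v_k,\theta^u|,
$$
as one sees by comparing $v_{k-1}$ with $Av_kF^{-1}$. Letting $k\to-\infty$ completes the proof of \eqref{formula}.

Let $\theta$ be either of the maps $\theta^s,\theta^u$, and take the limits below in the corresponding direction. By \eqref{formula}, \eqref{error} and \eqref{small}, for every $\alpha\in\wt H$ we have
$$
\theta E(\alpha)=\lim A^{-k}QE(\psi^k)E(\alpha)=\lim A^{-k}QE(\psi^k\alpha).
$$
In particular $\theta E(1)=\theta$. Using \eqref{error} and \eqref{small} once more, we obtain
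$$
\theta E(\alpha)E(\beta)=\lim A^{-k}QE(\psi^k\alpha)E(\beta)
=\lim A^{-k}QE(\psi^k\alpha\beta)=\theta E(\alpha\beta).
$$
Replacing $\alpha$ by $\alpha\beta^{-1}$ gives $\theta E(\alpha)E(\beta)^{-1}=\theta E(\alpha\beta^{-1})$. It follows by induction that if a product $W$ of maps $E(\beta)^{\pm1}$ induces the automorphism $\omega$ of $\Gamma$, then
\begin{equation}\label{words}
\theta W=\theta E(1)W=\theta E(\omega).
\end{equation}

Let $G$ be the group generated by $\E(H)$, and let $N=G\cap\Homeo_0(M)$. The maps $E(\beta)$ are all the lifts of the generators of $G$, so they generate the group of all lifts of elements of $G$. For $h\in N$ we may therefore apply \eqref{words} to $W=\wh h$, with $\omega=1$. This gives $\Theta\circ\wh h=\Theta$. By Proposition \ref{collapse} the group $N$ is collapsible. Since $\E(a)\E(b)\E(ab)^{-1}\in N$, the map $\E'=\rho\circ\E$ is a homomorphic section, and $q\circ\E(a)=\E'(a)\circ q$.

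Finally we prove that the rate is sharp. Choose a representative $r$ of each right coset of $\langle\varphi\rangle$ in $H$, and a homeomorphism $g_r$ in the class $r$. Define $\E(\varphi^jr)=\Phi^jg_r$, where $\Phi$ is the pseudo-Anosov homeomorphism in the class $\varphi$. Then $\E(\varphi^ka)=\Phi^k\E(a)$ for all $k\in\Z$ and $a\in H$. Hence
$$
\Delta(\varphi^ka,b)=\|\Phi^kh\Phi^{-k}\|,\qquad\text{where } h=\E(a)\E(b)\E(ab)^{-1}.
$$
The map $A^k$ is $\lambda^{|k|}$-Lipschitz for $d_0$, and $d_0$ is quasi-isometric to $d$. By \eqref{conj} we conclude that $\Delta(\varphi^ka,b)=O(\lambda^{|k|})$. \qed

\begin{thebibliography}{99}

\bibitem{bhmmw} J. Bowden, S. Hensel, K. Mann, E. Militon, R. Webb, \textsl{Rotation sets and actions on curves}. Adv. Math. 408 (2022)

\bibitem{bhw} J. Bowden, S. Hensel, R. Webb, \textsl{Quasi-morphisms on surface diffeomorphism groups}. J. Amer. Math. Soc. 35 (2022)

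\bibitem{ccmt} P.-E. Caprace, Y. Cornulier, N. Monod, R. Tessera, \textsl{Amenable hyperbolic groups}. J. Eur. Math. Soc. 17 (2015)

\bibitem{c-b} A. Casson, S. Bleiler, \textsl{Automorphisms of surfaces after Nielsen and Thurston}. Cambridge University Press (1988)

\bibitem{ch} L. Chen, \textsl{On the nonrealizability of braid groups by homeomorphisms}. Geom. Topol. 23, 3735--3749 (2019)

\bibitem{c-m} L. Chen, V. Markovic, \textsl{Non-realizability of the Torelli group as area-preserving homeomorphisms}. arXiv:1904.09490

\bibitem{c-s} L. Chen, N. Salter, \textsl{Global fixed points of mapping class group actions and a theorem of Markovic}. arXiv:2003.02440

\bibitem{farb} B. Farb, \textsl{Some problems on mapping class groups and moduli space}. Proc. Sympos. Pure Math. 74 (2006)

\bibitem{fa} A. Fathi, \textsl{Homotopical stability of pseudo-Anosov diffeomorphisms}. Ergodic Theory Dynam. Systems 10 (1990)

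\bibitem{flp} A. Fathi, F. Laudenbach, V. Po\'enaru, \textsl{Travaux de Thurston sur les surfaces}. Ast\'erisque 66--67 (1979)

\bibitem{f-h} J. Franks, M. Handel, \textsl{Complete semi-conjugacies for pseudo-Anosov homeomorphisms}. arXiv:0712.3069

\bibitem{g-t} A. Garc\'{\i}a-Sassi, F. Tal, \textsl{Essential factors for surface homeomorphisms}. arXiv:2610.16743

\bibitem{g-m} P.-A. Guih\'eneuf, E. Militon, \textsl{Hyperbolic isometries of the fine curve graph of higher genus surfaces}. arXiv:2311.01087

\bibitem{h-l} S. Hensel, F. Le Roux, \textsl{Rotation sets and axes in the fine curve graph for torus homeomorphisms}. arXiv:2509.26156

\bibitem{kl} E. Klarreich, \textsl{The boundary at infinity of the curve complex and the relative Teichm\"uller space}. Groups Geom. Dyn. 16 (2022)

\bibitem{k-p} B. Kolev, M.-C. P\'erou\`eme, \textsl{Recurrent surface homeomorphisms}. Math. Proc. Cambridge Philos. Soc. 124 (1998)

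\bibitem{lc} P. Le Calvez, \textsl{A periodicity criterion and the section problem on the mapping class group}. arXiv:1202.3106

\bibitem{ma} V. Markovic, \textsl{Realization of the mapping class group by homeomorphisms}. Invent. Math. 168, 523--566 (2007)

\bibitem{m-s} V. Markovic, D. \v Sari\'c, \textsl{The mapping class group cannot be realized by homeomorphisms}. arXiv:0807.0182

\bibitem{m-m} H. Masur, Y. Minsky, \textsl{Geometry of the complex of curves I: Hyperbolicity}. Invent. Math. 138 (1999)

\bibitem{mor} S. Morita, \textsl{Characteristic classes of surface bundles}. Invent. Math. 90, 551--577 (1987)

\end{thebibliography}
\end{document}
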